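\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\Tm}{\mathscr{T}}
\newcommand{\Cm}{\mathscr{C}}
\newcommand{\Dm}{\mathscr{D}}
\newcommand{\Rm}{\mathscr{R}}
\newcommand{\xv}{\mathbf{x}}
\newcommand{\yv}{\mathbf{y}}
\newcommand{\zv}{\mathbf{z}}
\newcommand{\dv}{\mathbf{d}}
\newcommand{\Nd}{\langle\mathbf{d}\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
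\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Manin--Peyre conjecture]{The Manin--Peyre conjecture\\ for torsor equations with an arbitrary polynomial term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Manin--Peyre conjecture is proved, over any number field and with a power saving, for all smooth split projective varieties whose Cox ring is defined by the sum of two squarefree monomials and an arbitrary nonzero polynomial, in disjoint sets of variables. Over $\Q$, its thin set version is proved when the two monomials are replaced by a ternary quadratic form. Spherical varieties of semisimple rank one of types $T$ and $N$ are special cases. In general there is no dense orbit, and the degree of the equation is unrestricted.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
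\tableofcontents

\section{Introduction}

\subsection{Manin's conjecture}

Let $X$ be a smooth projective variety over a number field $K$, with big anticanonical class and Picard rank $r$. For an anticanonical height $H$ and a set $U\subseteq X(K)$, write $N_{U,H}(B)$ for the number of points of $U$ of height at most $B$. The conjecture of Manin \cite{FMT}, as refined by Peyre \cite{Pe1,Pe2}, concerns Fano varieties and their close relatives. It asserts that
\begin{equation}\label{MP}
N_{U,H}(B)=(c+o(1))B(\log B)^{r-1}
\end{equation}
when $U$ is the complement of a suitable thin set. The number $c$ is Peyre's constant, recalled in \eqref{peyre}.

Results valid in arbitrary dimension come mostly from two sources. The circle method applies when the number of variables is large in terms of the degree; see \cite{Bi} for projective space, \cite{Sc,BB} for products of projective spaces, and \cite{PS} for certain subvarieties of toric varieties. Harmonic analysis applies when a linear algebraic group has a dense orbit, as on flag varieties \cite{FMT} and toric varieties \cite{BT}. Very recently, Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} obtained \eqref{MP} for equivariant compactifications of semisimple groups, of solvable groups (under a normal crossings condition), and of a class of spherical homogeneous spaces.

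Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG1} proposed a third approach, which starts from the shape of the relation in the Cox ring. We extend their main theorem to a class of varieties that need neither many variables nor a dense orbit.

\subsection{Spherical varieties of semisimple rank one}

We call $X$ \emph{split} if $\Pic X=\Pic X_{\overline K}$ and this group is free of finite rank. If the Cox ring of $X$ is $K[x_1,\dots,x_J]/(\Phi)$, with nonconstant homogeneous generators, we call $\Phi$ a \emph{torsor equation} of $X$. The nonhorospherical spherical varieties of semisimple rank one fall into types $T$ and $N$, with torsor equations
\begin{equation}\label{TN}
x_{11}x_{12}-x_{21}x_{22}-m(\zv)\qquad\text{and}\qquad x_{11}x_{12}-x_{21}^2-m(\zv),
\end{equation}
where $m$ is a monomial \cite[\S10.2]{BBDG1}.

The main result of \cite{BBDG1}, Theorem~10.1 there, gives \eqref{MP} for type $T$ over $\Q$ and one particular height. It assumes that $-K_X$ is semiample and that an ambient toric variety is smooth. It also imposes combinatorial conditions, some of which are checked for each variety by a linear program. The smooth Fano threefolds of type $N$ are treated in \cite{BBDG2}, where it is found that a thin exceptional set may be necessary.

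\subsection{An arbitrary polynomial term}

We show that none of these assumptions is needed, and that $m(\zv)$ may be replaced by any nonzero polynomial. Throughout, $H$ comes from an adelic metric that is Lipschitz at the archimedean places and locally constant at the others. This includes the heights of \cite{BBDG1}. Define the \emph{weight} of a nonconstant monomial $m$ by
\[
w(m)=\prod_a 2^{1-a},
\]
where $a$ runs over the \emph{distinct} positive exponents in $m$. Thus every squarefree monomial has weight $1$, and every other cubefree monomial has weight $1/2$.

\begin{theorem}\label{thm1}
Let $X$ be a smooth split projective variety over a number field $K$ with torsor equation
\begin{equation}\label{shape}
\Phi=\sum_{i=1}^k b_im_i(\xv_i)+F(\zv),\qquad \sum_{i=1}^k w(m_i)\ge 2.
\end{equation}
Here $\xv_1,\dots,\xv_k,\zv$ are disjoint sets of variables, $b_i\in K^\times$, the $m_i$ are monomials, and $F$ is any nonzero polynomial. Let $U$ be the set of rational points at which $F$ and all Cox coordinates are nonzero. Then there are $\delta>0$ and a polynomial $\mathscr P$ of degree at most $r-1$ such that
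\[
N_{U,H}(B)=B\,\mathscr P(\log B)+O(B^{1-\delta}).
\]
The coefficient of degree $r-1$ of $\mathscr P$ is Peyre's constant.
\end{theorem}

Variables that do not occur in $\Phi$ are counted among $\zv$. The basic case is
\[
x_1\cdots x_a-y_1\cdots y_b=F(\zv),
\]
and type $T$ corresponds to $a=b=2$ and a monomial $F$. There is no condition on the degree of $F$, on the grading, or on the Picard rank. The class $-K_X$ is automatically big, but it need not be nef.

\subsection{Ternary forms}

In type $N$, the two quadratic monomials have total weight $3/2$, and Theorem~\ref{thm1} does not apply. A different argument still allows an arbitrary $F$.

\begin{theorem}\label{thm2}
Let $X$ be a smooth split projective variety over $\Q$ with torsor equation $Q(\xv)-F(\zv)$, where $Q$ is a nondegenerate ternary quadratic form and $F$ is a polynomial in the remaining variables. Let $U$ be the set of rational points at which all Cox coordinates are nonzero and $-\det(Q)F(\zv)$ is not a square. Then $X(\Q)\setminus U$ is thin, and \eqref{MP} holds.
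\end{theorem}

\begin{cor}\label{cor}
Let $X$ be a smooth split projective variety with torsor equation $\Phi$.
\begin{enumerate}
\item[(a)] If $\Phi$ is a linear combination of monomials in disjoint sets of variables, of total weight greater than $2$, then the conclusion of Theorem~\ref{thm1} holds on a dense open subset.
\item[(b)] The same is true if $\Phi=Q(\xv)+F(\zv)$, where $Q$ is a quadratic form of rank at least $4$ and $F$ is arbitrary.
\item[(c)] Over $\Q$, the Manin--Peyre conjecture holds whenever $\Phi=Q(\xv)+F(\zv)$ with $Q$ of rank at least $3$.
\end{enumerate}
\end{cor}

The equations in (a) are of the general shape \cite[(1.2)]{BBDG1}. In Section~\ref{sec:appl} we describe Fano varieties covered by (b) and (c) on which all orbits of the automorphism group have arbitrarily large codimension. The limits of our results are discussed in Section~\ref{sec:final}.

\subsection{The methods}

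We count points on a universal torsor in boxes with sides $P_1,\dots,P_J$, indexed by the dual of the effective cone. This is the multi-height point of view of Peyre \cite{Pe3}; see also \cite{Bo,TTT}. In such a box all monomials of $\Phi$ have the same size. The difficulty is that some sides may be bounded while others are very long, so that no factor $B^\eps$ may be lost. For Theorem~\ref{thm1} we prove that the normalized count is a H\"older continuous function of $(1/P_1,\dots,1/P_J)$. This property continues the height zeta function beyond its pole, and it replaces the two hypotheses on which the transition method of \cite{BBDG1} rests.

The H\"older estimate comes from the circle method. As in \cite[Proposition~5.2]{BBDG1}, we apply mean value estimates to the first summands of $\Phi$ and Weyl's inequality to the last. We need a form of Weyl's inequality that holds for every polynomial and every box, and a form of Hua's lemma that loses only $R^\eps$ on major arcs of height $R$. The latter follows from the ordinary lemma because, on these arcs, all long sides can be shortened to a power of $R$.

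For Theorem~\ref{thm2} we fix $\zv$ and count points on the quadric $Q=F(\zv)$, by Duke's theorem or by an elementary argument. The main term involves the value at $1$ of a quadratic $L$-function, which must be averaged over the sparse set of values of $F$. Lemma~\ref{char} does this uniformly in the box.

\medskip\noindent\emph{Notational remarks.}
The letters $\delta$ and $C$ denote small and large positive constants that may change from line to line. Estimates involving $\eps$ hold for every $\eps>0$. Constants may depend on $K$, $X$ and $H$. Products and quotients of vectors are taken componentwise.

\part{Heights and measures on the torsor}

\section{Peyre's constant in Cox coordinates}

\subsection{The universal torsor}

Let $X$ be as in one of the two theorems. We may assume that $\Phi$ has coefficients in the ring of integers $\oo$ of $K$. For the following facts, see \cite[Chapters~1 and~3]{ADHL} and \cite{DP}.

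The Cox ring is factorial over $\overline K$. The degrees of the $x_j$ are nonzero and span the effective cone, which contains no line. Fix an ample class. Let $\Tm$ be the set of points of the hypersurface $\Phi=0$ at which this class lies in the cone spanned by the degrees of the nonzero coordinates. Then $\Tm\to X$ is a universal torsor under $T=\Hom(\Pic X,\mathbb G_{\rm m})\cong\mathbb G_{\rm m}^r$, and the complement of $\Tm$ in the hypersurface has codimension at least $2$.

We call a set of variables \emph{forbidden} if the ample class is not in the cone spanned by the degrees of the other variables, and the set is minimal with this property. Thus $\Tm$ is obtained by removing the common zeros of each forbidden set. Every forbidden set has at least two elements.

Since $\Tm$ is smooth, the Leray form $\omega=\mathrm d\xv/\mathrm d\Phi$ is regular and nowhere zero on $\Tm$, and
\[
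-K_X=\sum_j\deg x_j-\deg\Phi .
\]
In Theorem~\ref{thm1}, write $\deg\Phi$ as the mean of the $\deg m_i$, weighted by $w(m_i)$. In Theorem~\ref{thm2}, write it as two thirds of the sum of the degrees of the variables of $Q$. In both cases $-K_X$ becomes a combination of all $\deg x_j$ with positive coefficients, so it is big.

Let $\Cm\subseteq\Hom(\Pic X,\R)$ be the dual of the effective cone, and put $\kappa(h)=\langle -K_X,h\rangle$. We normalize $\mathrm dh$ by the lattice dual to $\Pic X$. Then $\alpha(X)$ is the volume of $\Cm\cap\{\kappa=1\}$ with respect to $\mathrm dh/\mathrm d\kappa$.

\subsection{Local measures}

Let $n$ be the degree of $K$, let $d_K$ be the absolute value of its discriminant, and let $\rho_K$ be the residue of $\zeta_K$ at $1$. On $K_v$ we use Lebesgue measure if $v$ is real, twice Lebesgue measure if $v$ is complex, and the measure with $\vol\oo_v=1$ if $v$ is finite. In the last case $q_v$ is the order of the residue field.

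By means of $\omega$, a rational function $f$ of degree $-K_X$ on $\Tm$ defines a rational section of $\omega_X^{-1}$. The quotients $H_v=|f|_v/\|f\|_v$ do not depend on $f$, and they define positive functions on $\Tm(K_v)$. Their product is a function $H$ on the adelic points of $\Tm$ that lifts the height. One has $H_v(t\xv)=|t^{-K_X}|_vH_v(\xv)$. Peyre's measure $\mu_v$ on $X(K_v)$ is the quotient of $|\omega|_v/H_v$ by the measure $\prod_i\mathrm dt_i/|t_i|_v$ on $T(K_v)$; compare \cite{Sa}. As $X$ is split, Peyre's constant is
\begin{equation}\label{peyre}
c=\alpha(X)\,\rho_K^r\,d_K^{-\dim X/2}\prod_{v\mid\infty}\mu_v(X(K_v))\prod_{v\nmid\infty}(1-q_v^{-1})^r\mu_v(X(K_v)).
\end{equation}
The absolute convergence of this product will be seen in the proofs.

\section{From boxes to heights}

Identify $K_\infty=K\otimes\R$ with $\R^n$ through an integral basis $\omega_1=1,\omega_2,\dots,\omega_n$, and let $|\cdot|$ be the maximum norm. For $h\in\Cm$ put
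\[
P_j=e^{\langle\deg x_j,h\rangle/n}\ge1,\qquad Z=e^{\langle\deg\Phi,h\rangle/n}.
\]
Then every monomial of $\Phi$ takes the value $Z$ at $P=(P_j)$, and $e^{\kappa(h)}=(P_1\cdots P_J/Z)^n$.

A \emph{test function} is a product $\Psi=W\varphi$ of the following kind.
\begin{itemize}
\item $W$ is a Lipschitz function on $K_\infty^J$ supported in $|\xv|\le 1/2$.
\item $\varphi=\varphi_S\prod_{v\notin S}\varphi_v$, where $S$ is a sufficiently large finite set of finite places and $\varphi_S$ is locally constant on $\prod_{v\in S}\oo_v^J$.
\item For finite $v\notin S$, the function $\varphi_v$ is the indicator of those $\xv\in\oo_v^J$ for which every forbidden set contains a unit.
\item The supports of $W$ and $\varphi_S$ meet the hypersurface $\Phi=0$ only within $\Tm$.
\end{itemize}
Define
\[
\nu_\Psi(h)=e^{-\kappa(h)}\sum_{\xv}W(\xv/P)\varphi(\xv),\qquad
\Sing(\Psi)=d_K^{-(J-1)/2}\int_{\Tm(\A_K)}\Psi\,\prod_v|\omega|_v,
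\]
where the sum runs over the points of $\Tm(K)\cap\oo^J$ above $U$. We extend both definitions linearly.

\begin{prop}\label{transition}
Suppose that the product \eqref{peyre} converges absolutely.
\begin{enumerate}
\item[(a)] Suppose that for every $\varphi$ there is $\delta>0$ such that, uniformly in $W$ and in $h,h'\in\Cm$,
\begin{equation}\label{holder}
\nu_\Psi(h)\ll\|W\|_\infty,\qquad
\nu_\Psi(h)-\nu_\Psi(h')\ll\|W\|_{\rm Lip}\max_j|1/P_j-1/P_j'|^\delta .
\end{equation}
Suppose also that $\nu_\Psi(h)\to\Sing(\Psi)$ as $\min_jP_j\to\infty$. Then the conclusion of Theorem~\ref{thm1} holds.
\item[(b)] Suppose that the first bound in \eqref{holder} holds, and that $\nu_\Psi(\tau\xi)\to\Sing(\Psi)$ as $\tau\to\infty$, for all $\Psi$ and all $\xi\in\Cm$ outside a fixed finite union of hyperplanes. Then \eqref{MP} holds.
\end{enumerate}
\end{prop}

\begin{proof}
At the finite places, multiply the measure on $T(K_v)$ by $(1-q_v^{-1})^{-r}$. Let $\Dm$ be a relatively compact fundamental domain for $T(K)$ in the subgroup of $T(\A_K)$ on which all characters have absolute value $1$. Every class in $T(\A_K)/T(K)$ has a unique representative $t_0\exp(h/n)$ with $t_0\in\Dm$ and $h\in\Hom(\Pic X,\R)$. The measure becomes $\mathrm dt_0\dd h$, and the class number formula gives $\vol\Dm=(\rho_Kd_K^{1/2})^r$.

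Since $\Tm(K_v)/T(K_v)=X(K_v)$ is compact, there is a compactly supported function $u_v\ge0$ on $\Tm(K_v)$, smooth or locally constant, with $\int u_v(t^{-1}\xv)\dd t=1$ for all $\xv$. For almost all $v$ we take $u_v=\varphi_v$, and $H_v=1$ on its support. Put $u=\prod u_v$. We translate finitely many $u_v$ along a cocharacter that is positive on all $\deg x_j$. In this way we arrange that, for $t_0\in\Dm$, the function $u(t_0^{-1}\xv)$ is supported on points that are integral at the finite places and satisfy $|\xv|<1/2$. By \eqref{peyre},
\begin{equation}\label{const}
c=\alpha(X)\,\vol(\Dm)\,\Sing(u/H).
\end{equation}
For a function $g$ on $(0,\infty)$, unfolding gives
\begin{equation}\label{unfold}
\sum_{x\in U}g(H(x))=\int_\Dm\int_\Cm e^{\kappa(h)}\nu_\Psi(h)\dd h\dd t_0,\qquad
\Psi(\xv)=u(t_0^{-1}\xv)\,g\bigl(e^{\kappa(h)}H(\xv)\bigr),
\end{equation}
subject to absolute convergence. Only $h\in\Cm$ contribute, because nonzero integers satisfy $|x_j|\ge1$. For smooth $g$, each $\Psi$ is the restriction to $\Tm$ of a linear combination of test functions, and only finitely many $\varphi$ occur.

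(a) Take $g(y)=y^{-s}$ with $\Re s>1$. The height zeta function is then the integral over $\Dm$ of
\[
\int_\Cm\nu(h)e^{-(s-1)\kappa(h)}\dd h,
\]
where $\nu$ belongs to $u(t_0^{-1}\xv)H(\xv)^{-s}$. The Lipschitz norms are $O(1+|s|)$ in vertical strips. Cut $\Cm$ into simplicial cones. If one of them has generators $h_1,\dots,h_r$ with $\kappa(h_i)=1$, substitute $h=-\sum_i(\log y_i)h_i$. Up to a constant, its contribution is
\begin{equation}\label{cube}
\int_{[0,1]^r}\nu(\yv)\,(y_1\cdots y_r)^{s-2}\dd\yv .
\end{equation}
Each $1/P_j$ is a nonconstant monomial in $\yv$ with nonnegative real exponents. Hence $\nu$ extends to a H\"older function on the closed cube, holomorphic in $s$, whose value at the origin is given by $\Sing$.

For $I\subseteq\{1,\dots,r\}$, let $\yv_I$ arise from $\yv$ by setting the coordinates outside $I$ to zero. Put $\nu_I(\yv)=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}\nu(\yv_{I'})$. Then $\nu=\sum_I\nu_I$, the function $\nu_I$ depends only on $\yv_I$, and $\nu_I\ll(1+|s|)\min_{i\in I}y_i^\delta$ for $I\neq\emptyset$. So the contribution of $\nu_I$ to \eqref{cube} is $(s-1)^{|I|-r}$ times a function that is holomorphic and of polynomial growth in $\Re s>1-\delta/(2r)$.

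Thus the height zeta function continues to such a half-plane, with at most a pole at $s=1$. By \eqref{const} and $\int_\Cm e^{-\kappa}=(r-1)!\,\alpha(X)$, the coefficient of $(s-1)^{-r}$ is $(r-1)!\,c$. For a Dirichlet series with nonnegative coefficients, such a continuation with polynomial growth yields the asserted formula \cite[Appendix~A]{CLT}.

(b) Take $g(y)=g_0(y/B)$ with $g_0\in C_c^\infty(0,\infty)$. Substitute $h=\log(bB)\xi$ with $\kappa(\xi)=1$. Then $b$ is confined to a compact subset of $(0,\infty)$, and $\Psi$ depends only on $b$ and $t_0$. By dominated convergence and \eqref{const}, the expression \eqref{unfold} is $(c\int g_0+o(1))B(\log B)^{r-1}$. Approximate the indicator of $(1/2,1]$ from both sides and sum over dyadic ranges.
\end{proof}

\part{The asymptotic formulae}

\section{The circle method}\label{sec:circle}

In this section we prove Theorem~\ref{thm1}. Fix $\varphi$, and let $D\in\mathbb N$ be a period of $\varphi_S$. Constants may depend on these data.

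\subsection{Exponential sums}

Write $\mathrm e(y)=\exp(2\pi i\Tr y)$. Let $\oo^\vee$ be the inverse different, and give $\TT=K_\infty/\oo^\vee$ its probability measure. For $R\ge1$ the major arcs are
\[
\MM(R)=\{\vartheta+\gamma/Z:\ \vartheta\in\TT\text{ has order at most }R,\ |\gamma|\le R\}.
\]
They have measure $O(R^{2n+1}Z^{-n})$, and they are disjoint if $Z\ge CR^3$.

For a tuple $\dv=(\mathfrak d_j)$ of nonzero ideals, let $\Nd$ be the product of their norms. A \emph{cell} is a set of vectors in which each coordinate $x_j$ runs over the nonzero elements of $\mathfrak d_j$ that lie in a given class modulo $D$ and in $P_j\mathscr B_j$, where $\mathscr B_j\subseteq[-1,1]^n$ is a product of intervals. All successive minima of an ideal are comparable, so there are $O(P_j^n/\mathrm N\mathfrak d_j)$ choices for $x_j$, whatever the size of $P_j$. A \emph{normalized} sum is one divided by $P_j^n$ for each summation variable $x_j$.

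We shall use the following remark three times. Let $G$ be a fixed polynomial over $\oo$ with $G(P\yv)=ZG(\yv)$. On $\MM(R)$ we have
\[
\mathrm e\bigl((\vartheta+\gamma/Z)G(\xv)\bigr)=\mathrm e(\vartheta G(\xv))\,\mathrm e(\gamma G(\xv/P)).
\]
The first factor and the congruence conditions of a cell have a period $O(R\Nd)$. The second factor has Lipschitz constant $O(R)$ in $\xv/P$. Hence the normalized sum over $x_j$ may be replaced by an integral over $x_j/P_j$ and an average over residue classes, with error
\begin{equation}\label{riemann}
O(R^2\Nd/P_j).
\end{equation}
As a function of $(\vartheta,\gamma)$, the result no longer depends on $P_j$.

\begin{lemma}\label{weyl}
Let $g(\alpha)$ be the normalized sum of $\mathrm e(\alpha F(\zv))$ over those $\zv$ in a cell for which $F(\zv)\ne0$. If $L\ge2$ and $|g(\alpha)|\ge1/L$, then $\Nd\ll L$ and $\alpha\in\MM(L^C)$.
\end{lemma}

\begin{proof}
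The first assertion is the trivial bound. Detect the congruence conditions by additive characters. We may then drop these conditions, at the cost of adding a linear phase whose coefficients have a common denominator $O(L)$.

We argue by induction on the number of variables. For this purpose we allow any polynomial $F$ over $\oo$ of bounded degree whose coefficients have size at most $L$ and whose monomials $\zv^\mu$ all satisfy $P^\mu\ge Z/L$. The hypothesis forces $F\neq0$. If $F$ is constant, then $Z\le L$ and $\MM(L^C)=\TT$.

Let $C_1$ be a large constant. If some $P_j$ is at most $L^{C_1}$, fix $z_j$ so that the remaining normalized sum is $\gg1/L$. The specialized polynomial satisfies the same assumptions with a power of $L$ in place of $L$, and the induction hypothesis applies.

Now suppose that all $P_j$ exceed $L^{C_1}$. The conditions $z_j\ne0$ and $F(\zv)\ne0$ affect the sum by $O(1/\min P_j)$, so we drop them. In coordinates, the phase is a real polynomial of degree at most $d=\deg F$ in integer variables. Let $b\zv^\mu$ be a term of $F$ of degree $d$, and let $1\le i\le n$. Some monomial of degree $d$ in the integer variables has size $P^\mu$, and its coefficient is a bounded positive integer multiple of $\Tr(\alpha b\omega_i)$. If $d=1$, the linear phase is added to this coefficient.

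Apply Weyl differencing along $d-1$ of the $d$ factors of this monomial. The phase becomes linear in the last factor, with slope $\beta u_1\cdots u_{d-1}$. Here the $u_l$ are the shifts, and $\beta$ is a bounded positive integer multiple of the coefficient. Therefore
\[
\|\beta u_1\cdots u_{d-1}\|\le L^C/P_j
\]
for a proportion at least $L^{-C}$ of the shifts, where $P_j$ is the side belonging to the last factor.

We now use Vinogradov's lemma \cite[Lemma~3.2]{GT}. It states that if $0<\eta<1/2$ and $\|\beta u\|\le\theta$ for at least $\eta Y$ integers $|u|\le Y$, where $\theta\le\eta^C$ and $Y\ge\eta^{-C}$, then $\|q\beta\|\le\eta^{-C}\theta/Y$ for some $1\le q\le\eta^{-C}$. Apply it to $u_1,\dots,u_{d-1}$ in turn, each time fixing $q$ by the pigeonhole principle. This is permitted if $C_1$ is large, and it gives $\|q\beta\|\le L^C/P^\mu$ with $q\le L^C$.

Taking a common $q$ for all $i$, and clearing the denominator of the linear phase, we find that $qb\alpha$ is within $L^C/Z$ of $\oo^\vee$. Multiplication by $\mathrm N(b)/b\in\oo$ shows that $\alpha\in\MM(L^C)$.
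\end{proof}

\subsection{Mean values}

Let $m=\prod_jx_j^{a_j}$ be a monomial and let $b\in\oo\setminus\{0\}$. In this subsection the $P_j\ge1$ are arbitrary, $Z=m(P)$, and $f(\alpha)$ is the normalized sum of $\mathrm e(\alpha bm(\xv))$ over a cell. The next proof adapts that of Hua's lemma \cite[Lemma~2.5]{Va}.

\begin{lemma}\label{hua}
If $s\ge2/w(m)$, then $Z^n\int_\TT|f|^s\dd\alpha\ll Z^\eps\Nd^{-s/2}$.
\end{lemma}

\begin{proof}
Write $w(m)=2^{-\ell}$. Since $f\ll\Nd^{-1}$, we may take $s=2^{\ell+1}$. The integral then counts solutions of an equation, so we may enlarge the cell to all nonzero $x_j\in\mathfrak d_j$ with $|x_j|\ll P_j$. A nonzero integer of size $Z^{O(1)}$ has $O(Z^\eps)$ divisors of size $Z^{O(1)}$. We may therefore merge variables with equal exponents into their product, and assume that $\ell=\sum_j(a_j-1)$.

Put $A_j=P_j^n/\mathrm N\mathfrak d_j$ and $A=\prod_jA_j$. We may assume that $A_1\ge A_2\ge\dots\gg1$. Let $j_1\le\dots\le j_\ell$ be the list in which each $j$ occurs $a_j-1$ times. With $\tilde f=\Nd f$, we claim that
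\[
I_l:=\int_\TT|\tilde f|^{2^{l+1}}\dd\alpha\ll\frac{Z^\eps}{AA_{j_1}\cdots A_{j_l}}\qquad(0\le l\le\ell).
\]
For $l=0$ this follows from the divisor bound. For $l\ge1$, Weyl differencing in $x_{j_1},\dots,x_{j_l}$ gives
\[
|\tilde f(\alpha)|^{2^l}\ll\sum_yc_y\,\mathrm e(\alpha by).
\]
Here $c_yAA_{j_1}\cdots A_{j_l}$ counts the choices of $\xv$ and of $l$ shifts for which the differenced monomial equals $y$.

The differenced monomial is the product of the shifts and of one nonconstant polynomial in each $x_j$. Hence $c_y\ll Z^\eps/(AA_{j_1}\cdots A_{j_l})$ for $y\ne0$. It vanishes only if a shift is zero or a differenced variable takes one of $O(1)$ values, so $c_0\ll1/A_{j_l}$. The Fourier coefficients of $|\tilde f|^{2^l}$ are nonnegative and have sum $O(1)$. Thus $I_l\ll c_0I_{l-1}+\max_{y\ne0}c_y$, which proves the claim.

For $l=\ell$ we obtain $I_\ell\ll Z^{\eps-n}\prod_j\mathrm N\mathfrak d_j^{a_j}$. Since $a_j\le2^\ell=s/2$, the lemma follows.
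\end{proof}

On the major arcs, the factor $Z^\eps$ can be removed.

\begin{lemma}\label{sharp}
Let $s\ge2/w(m)$ and $\eta>0$. There is $\delta>0$ such that, for all $R\ge1$,
\[
\Bigl(Z^n\int_{\MM(R)}|f|^s\dd\alpha\Bigr)^{1/s}\ll R^\eta\Nd^{-1/2-\delta}.
\]
\end{lemma}

\begin{proof}
Let $M=(2R\Nd)^C$ with $C$ large. Put $P_j'=\min(P_j,M)$ and $Z'=m(P')$, and define $f'$ using these sides. We first show that
\begin{equation}\label{short}
Z^n\int_{\MM(R)}|f|^s\dd\alpha\ll(R\Nd)^\eps\Nd^{-s/2}.
\end{equation}
If $P'=P$, this follows directly from Lemma~\ref{hua}. Otherwise $Z'\ge M$, so the arcs of height $R$ for $Z'$ are disjoint. By \eqref{riemann},
\[
f(\vartheta+\gamma/Z)=f'(\vartheta+\gamma/Z')+O(R^2\Nd/M).
\]
Hence the left side of \eqref{short} is $\ll Z'^{\,n}\int_\TT|f'|^s+R^{2n+1}(R^2\Nd/M)^s$. As $Z'\le M^{O(1)}$, Lemma~\ref{hua} again gives \eqref{short}.

The same integral is trivially $O(R^{2n+1}\Nd^{-s})$. Take a geometric mean of the two bounds, with a small weight on the trivial one, and then take $\eps$ small in terms of that weight.
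\end{proof}

\subsection{The minor arcs}

By inclusion--exclusion, $\prod_{v\notin S}\varphi_v(\xv)=\sum_\dv\mu(\dv)$, where the sum is over tuples with $\mathfrak d_j\mid x_j$ for all $j$. The function $\mu$ is multiplicative, bounded at each prime, and supported on tuples of squarefree ideals. Forbidden sets have at least two elements, so on this support a prime dividing one $\mathfrak d_j$ divides at least two. Therefore
\begin{equation}\label{moebius}
\sum_\dv|\mu(\dv)|\,\Nd^{-1/2-\eps}<\infty .
\end{equation}

For the moment, let $W$ be any smooth function supported in $|\xv|\le1$, and let $\|W\|$ be its $C^{nJ}$-norm. Let $E_\dv(\alpha)$ be the normalized sum of $W(\xv/P)\varphi_S(\xv)\mathrm e(\alpha\Phi(\xv))$ over all nonzero $x_j\in\mathfrak d_j$ with $F(\zv)\ne0$. By orthogonality,
\[
\nu_\Psi(h)=\sum_\dv\mu(\dv)\nu_\dv(h),\qquad\nu_\dv(h)=Z^n\int_\TT E_\dv(\alpha)\dd\alpha .
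\]

\begin{prop}\label{minor}
For $h\in\Cm$ and $R\ge1$ one has
\[
Z^n\int_\TT|E_\dv|\dd\alpha\ll\|W\|\Nd^{-1/2-\delta},\qquad
Z^n\int_{\TT\setminus\MM(R)}|E_\dv|\dd\alpha\ll\|W\|R^{-\delta}\Nd^{-1/2-\delta}.
\]
The same bounds hold, without the factor $\|W\|$, if $W$ is the indicator of a product of subintervals of $[-1,1]$.
\end{prop}

\begin{proof}
A smooth $W$ is an integral of such indicators against its mixed derivative, so it suffices to treat indicators. We may also fix a residue class modulo $D$. Then $E_\dv$ is a bounded multiple of $f_1\cdots f_kg$, with sums as in the preceding lemmas. Write $\dv=(\dv_1,\dots,\dv_k,\dv_0)$ accordingly. By \eqref{shape}, there are $s_i\ge2/w(m_i)$ with $\sum1/s_i=1$.

Divide $\TT$ dyadically according to the size $1/L$ of $|g|$. By Lemma~\ref{weyl}, the set belonging to $L$ is contained in $\MM(L^C)$, and it is empty unless $L\gg\langle\dv_0\rangle$. By H\"older's inequality and Lemma~\ref{sharp}, with $\eta$ small, this set contributes
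\[
\ll L^{-7/8}\prod_{i=1}^k\langle\dv_i\rangle^{-1/2-\delta}.
\]
Outside $\MM(R)$ we have in addition $L\ge R^{1/C}$. Summation over $L$ gives both bounds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

We verify the hypotheses of Proposition~\ref{transition}(a). The first bound in \eqref{holder} follows from Proposition~\ref{minor}, applied with trivial $\dv$, with $\varphi_S=1$, and with the indicator of the whole cube.

\smallskip\noindent\emph{H\"older continuity.}
Let $W$ be smooth, and write $\max_j|1/P_j-1/P_j'|=M^{-2}$. We may assume that $M$ is large. Call $j$ \emph{short} if $\min(P_j,P_j')\le M$, and \emph{long} otherwise. For short $j$ we have $P_j/P_j'=1+O(1/M)$. Put $R=M^{1/(8n+8)}$, and suppose that $\Nd\le R$. Let $E'_\dv$ be the sum belonging to $h'$. We claim that on the arcs of height $R$,
\begin{equation}\label{compare}
E_\dv(\vartheta+\gamma/Z)-E_\dv'(\vartheta+\gamma/Z')\ll\|W\|R^3/M .
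\end{equation}
To see this, fix the short variables. If $F$ then vanishes identically, they contribute to neither sum. Otherwise we drop the condition $F\ne0$ at a cost $O(\|W\|/M)$, and we apply \eqref{riemann} to the long variables. The two resulting expressions differ only in the factors $P_j^{-n}$ and the arguments $x_j/P_j$ for short $j$. This proves \eqref{compare}.

If $Z,Z'\ge R^4$, the arcs are disjoint, and Proposition~\ref{minor} gives
\begin{equation}\label{diff}
\nu_\dv(h)-\nu_\dv(h')\ll\|W\|\bigl(R^{4n+4}/M+R^{-\delta}\Nd^{-1/2-\delta}\bigr).
\end{equation}
If $\min(Z,Z')<R^4$, all variables occurring in $\Phi$ are short, and $Z/Z'=1+O(1/M)$. The phase does not involve the long variables, so the same comparison gives $E_\dv(\alpha)-E'_\dv(\alpha)\ll\|W\|R/M$ for every $\alpha$. Thus \eqref{diff} holds in this case too.

Now sum over $\dv$. We use \eqref{diff} for $\Nd\le R$ and the first bound of Proposition~\ref{minor} for $\Nd>R$. By \eqref{moebius}, this gives $\nu_\Psi(h)-\nu_\Psi(h')\ll\|W\|M^{-\delta}$. If $W$ is only Lipschitz, smooth it at a scale that is a small negative power of $M$, and estimate the difference by the first bound in \eqref{holder}. This proves \eqref{holder}.

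\smallskip\noindent\emph{The limit.}
By the first bound in \eqref{holder}, we may again take $W$ smooth. Put $\widehat W(\gamma)=\int W(\yv)\mathrm e(\gamma\Phi(\yv))\dd\yv$. Let $\widehat\varphi_\dv(\vartheta)$ be the mean value, over $\xv\in\oo^J$, of $\varphi_S(\xv)\mathrm e(\vartheta\Phi(\xv))$ times the indicator of $\dv\mid\xv$. Apply \eqref{riemann} to all variables, let $\min P_j\to\infty$, and then let $R\to\infty$. Since $\oo$ and $\oo^\vee$ have covolumes $d_K^{1/2}$ and $d_K^{-1/2}$, Proposition~\ref{minor} gives
\[
\nu_\dv(h)\longrightarrow d_K^{-(J-1)/2}\int_{K_\infty}\widehat W(\gamma)\dd\gamma\sum_{\vartheta\in K/\oo^\vee}\widehat\varphi_\dv(\vartheta).
\]
The same passage to the limit in Proposition~\ref{minor} shows that $\widehat W$ is integrable and that $\sum_\vartheta|\widehat\varphi_\dv(\vartheta)|\ll\Nd^{-1/2-\delta}$.

By \eqref{moebius} we may sum over $\dv$ with weights $\mu(\dv)$. The result is the singular series of $\varphi$, which is therefore an absolutely convergent Euler product. On the support of each local factor of $\Psi$, the map $\Phi$ is a submersion along $\Phi=0$. Fourier inversion thus identifies the singular integral and the Euler factors with the local integrals in $\Sing(\Psi)$. In particular \eqref{peyre} converges absolutely, and $\nu_\Psi(h)\to\Sing(\Psi)$. \qed

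\section{Character sums}

From now until the end of Section~\ref{sec:ternary}, we are in the situation of Theorem~\ref{thm2}. The form $Q$ is homogeneous for the grading. After rescaling $\Phi$ and the variables, we may therefore assume that $Q$ and $F$ are integral and that one of the following holds.
\begin{enumerate}
\item[(I)] The three variables of $Q$ have the same degree.
\item[(II)] $Q=s^2-xy$ and $\deg x\ne\deg y$.
\end{enumerate}
In both cases $\deg F$ is divisible by $2$, so the square class of $F$ at a rational point of $X$ is well defined.

The polynomial $F$ is not a constant multiple of a square. Otherwise the relation would take the form $xy=(s-F_1)(s+F_1)$ over $\overline\Q$, and the Cox ring would not be factorial. The generic fiber of the projection to $\zv$ is geometrically integral, so $F$ is not a square in $\overline\Q(\Tm)$ either. Hence $X(\Q)\setminus U$ is thin.

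Fix an integer $c_0$ in the square class of $-\det Q$ that is divisible by $4$ and by all primes of bad reduction of $Q$. Put $G=c_0F$. For $G(\zv)\neq0$, let $\chi_\zv$ be the Kronecker symbol $(G(\zv)/\cdot)$, and let $\Delta(\zv)$ be the squarefree integer in the square class of $G(\zv)$.

We write $\EE$ for the normalized sum over all $\zv$ with $0<|z_j|\le P_j$ and $F(\zv)\ne0$. For a set of such $\zv$, we write $\PP$ for the normalized sum of its indicator. All estimates in the next lemma are uniform in $h\in\Cm$.

\begin{lemma}\label{char}
There is $\delta>0$ with the following properties.
\begin{enumerate}
\item[(a)] $\PP(d\mid G(\zv))\ll d^{-\delta}$ for all $d\in\mathbb N$.
\item[(b)] $\PP(\Delta(\zv)=\Delta)\ll\max(|\Delta|,\min_jP_j)^{-\delta}$ for all squarefree $\Delta$.
\item[(c)] Fix a Dirichlet character $\psi$. Put
\[
M_\psi(\zv)=\sup_{t\ge1}\,t^{\delta-1}\Bigl|\sum_{m\le t}\psi(m)\chi_\zv(m)\Bigr|
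\]
if $\psi\chi_\zv$ is nonprincipal, and $M_\psi(\zv)=0$ otherwise. Then $\EE M_\psi^4\ll_\psi1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $d\ll Z$. The quantity in question is $d^{-1}\sum_{a\bmod d}g(a/d)$, where $g$ is the sum of Lemma~\ref{weyl} for the polynomial $G$. Only $O(L^{3C})$ of the points $a/d$ lie in $\MM(L^C)$. This gives the bound $O(1/L+L^{3C}/d)$, and we take $L$ to be a small power of $d$.

For (b) and (c) we use a second moment estimate. Given $t\ge2$, fix the variables with $P_j<t^3$. This leaves a polynomial $G_1$ with coefficients of size $t^{O(1)}$. Call it \emph{degenerate} if it is a constant multiple of a square. In that case $|\Delta(\zv)|\ll t^{C_0}$ by Gauss's lemma, with $C_0$ depending only on $G$.

Suppose that $G_1$ is not degenerate. The degenerate polynomials of bounded degree form a closed subscheme defined over $\Z$. Hence there is a positive integer $A\le t^{O(1)}$ such that $G_1$ remains nondegenerate modulo every prime $p\nmid A$. For these primes, the mean of $(G_1/p)$ over a full period is $O(p^{-1/2})$ by the Lang--Weil estimate. For $m,m'\le t$, the mean of $\chi_\zv(mm')$ over the remaining variables differs from its mean over a full period by $O(1/t)$. The latter is $O(t^\eps l^{-1/2})$ if $mm'=lab^2$ with $l$ squarefree and prime to $A$, and $a\mid A$. Summing over $m,m'$ and over the fixed variables, we obtain
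\begin{equation}\label{second}
\EE\Bigl(\mathbf 1_{G_1\text{ nondegenerate}}\Bigl|\sum_{m\le t}\epsilon_m\chi_\zv(m)\Bigr|^2\Bigr)\ll t^{1+\eps}\qquad(|\epsilon_m|\le1).
\end{equation}

(b) We use the square sieve \cite{HB}. Let $t$ be a small power of $\max(|\Delta|,\min P_j)$, which we may assume to be large. Then either no variable is fixed, or $|\Delta|$ is too large to arise from a degenerate $G_1$. So only nondegenerate $G_1$ contribute. Take $\epsilon_m=(\Delta/m)$ for odd primes $m$, and $\epsilon_m=0$ otherwise. If $\Delta(\zv)=\Delta$, the sum in \eqref{second} counts the primes $p\le t$ that do not divide $G(\zv)$. The mean number of $p\le t$ that do divide $G(\zv)$ is $O(\log t)$. Markov's inequality and \eqref{second} therefore give $\PP(\Delta(\zv)=\Delta)\ll t^{-1+\eps}$.

(c) Let $\delta_0$ be an exponent admissible in (a) and (b), and put $S_\zv(t)=\sum_{m\le t}\psi\chi_\zv(m)$. We restrict throughout to $\zv$ for which $\psi\chi_\zv$ is nonprincipal. We first show that, for some $\delta_1>0$,
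\begin{equation}\label{first}
\EE|S_\zv(t)|\ll t^{1-\delta_1}.
\end{equation}
By \eqref{second}, it suffices to consider $\zv$ with $\Delta=\Delta(\zv)\ll t^{C_0}$. Let $\chi_\Delta$ be the associated primitive character, and let $S_\Delta$ be the summatory function of $\psi\chi_\Delta$. Then
\[
|S_\zv(t)|\le\sum_{d\mid G(\zv)}|S_\Delta(t/d)|.
\]
Let $\eta>0$ be small. By (a), the terms with $d>t^\eta$ have mean $O(t^{1-\eta\delta_0})$.

Call $\Delta$ \emph{exceptional} if $|S_\Delta(t/d)|>t^{1-2\eta}$ for some $d\le t^\eta$. For other $\Delta$, the terms with $d\le t^\eta$ contribute at most $t^{1-\eta}$. We count exceptional $\Delta$ by the classical device of applying the large sieve \cite[Theorem~7.13]{IK} to a power of the sum. For a fixed integer $l\ge2C_0$, it gives
\[
\sum_{\Delta\ll t^{C_0}}|S_\Delta(t/d)|^{2l}\ll(t^{2C_0}+t^l)\,t^{l+\eps}\ll t^{2l+\eps}.
\]
So there are $O(t^{(4l+2)\eta})$ exceptional $\Delta$. As $\psi\chi_\Delta$ is nonprincipal, periodicity shows that each of them satisfies $|\Delta|\gg t^{1/2}$. By (b), together they occur with frequency $O(t^{(4l+2)\eta-\delta_0/2})$. For small $\eta$ this proves \eqref{first}.

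Finally, $|S_\zv(t)|\le t$ and $|S_\zv(t)-S_\zv(t')|\le|t-t'|+1$. Hence
\[
M_\psi(\zv)^4\ll1+\int_1^\infty|S_\zv(t)/t|^4\,t^{5\delta-1}\dd t .
\]
By \eqref{first}, the right side has bounded mean if $5\delta<\delta_1$.
\end{proof}

\section{Upper bound estimates}

Write $N=F(\zv)$, so that $N\ll Z$. From now on we restrict to $\zv$ for which $G(\zv)$ is not a square. Let $M_1$ belong to the trivial character, so that $M_1(\zv)\ge1$. With a large constant $C$, put
\[
\mathscr E(\zv)=M_1(\zv)\prod_{p\mid N}(1+C/p).
\]
The fourth power of the product is $\ll\sum_{d\mid N}d^{\eps-1}$. Hence parts (a) and (c) of Lemma~\ref{char} give
\begin{equation}\label{L2}
\EE\,\mathscr E^2\ll1 .
\end{equation}

Let $f=\prod_vf_v$ be a compactly supported function on $\A_\Q^3$, with $f_\infty$ continuous and each $f_p$ locally constant. Let $\sigma_v$ be the integral of $f_v$ over the quadric $Q=N$ with respect to the Leray measure. For fixed $f_v$ it is bounded independently of $N$, because $Q$ has rank $3$. If $f_p$ is the indicator of $\Z_p^3$, then
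\begin{equation}\label{sigma}
\sigma_p=1+\chi_\zv(p)/p\quad(p\nmid c_0N),\qquad\sigma_p=1+O(1/p)\quad\text{in general}.
\end{equation}
Products over $p$ are taken in increasing order. Since $L(1,\chi_\zv)\ll M_1(\zv)$, we have $\prod_p\sigma_p\ll\mathscr E(\zv)$.

Put $\mathsf G=\mathrm{SO}(Q)$, and give $[\mathsf G]=\mathsf G(\Q)\backslash\mathsf G(\A_\Q)$ its probability measure. We use Siegel's mass formula in Weil's form \cite{We}. It states that if $-N\det Q$ is not a square, then
\begin{equation}\label{siegel}
\Rm(g)=\sum_{\xv\in\Q^3,\ Q(\xv)=N}f(g^{-1}\xv)\qquad\text{satisfies}\qquad
\int_{[\mathsf G]}\Rm(g)\dd g=\sigma_\infty\prod_p\sigma_p .
\end{equation}
Indeed, $\mathsf G$ acts transitively on the rational and on the adelic points of the quadric by Witt's theorem, and both $\mathsf G$ and the anisotropic stabilizer have Tamagawa number $2$.

\begin{lemma}\label{upper}
The number of integral solutions of $Q(\xv)=N$ with $|x_j|\le P_j$ is $O(Z^{1/2}\mathscr E(\zv))$. Let $p$ be a prime. If we require $p\mid\xv$ in case {\rm(I)}, or $p\mid xy$ in case {\rm(II)}, the number is $O(p^{-1/2}Z^{1/2}\mathscr E(\zv))$.
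\end{lemma}

\begin{proof}
In case (I), all three sides equal $Z^{1/2}$. Let every $f_p$ be the indicator of $\Z_p^3$. Let $f_\infty(\xv)=W_1(\xv/Z^{1/2})$, where $W_1\ge0$ equals $1$ on a large ball. Then $\Rm(g)$ is at least the number of solutions for all $g$ in a fixed neighborhood of the identity. As $\sigma_\infty\ll Z^{1/2}$, the first bound follows from \eqref{siegel}. For the second, replace $N$ and $Z$ by $N/p^2$ and $Z/p^2$. This changes only the Euler factor at $p$.

In case (II), note that $xy\ne0$. It suffices to count solutions of $s^2-lxy=N$, where $l\in\{1,p\}$, in a box with $P_xP_y=Z/l$ and $P_y\le P_x$. Let $\varrho(y)$ be the number of square roots of $N$ modulo $y$. For a prime $q$ we have $\varrho(q^j)\ll q^{\lfloor j/2\rfloor}$. On integers prime to $c_0N$ we have $\varrho\le1*\chi_\zv$. The function $1*\chi_\zv$ is nonnegative, and its sum up to $Y$ is $O(YM_1(\zv))$. Separating the part of $y$ composed of primes dividing $lc_0N$, we obtain
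\begin{equation}\label{rho}
\sum_{y\le Y}\varrho(ly)\ll Y\mathscr E(\zv)\qquad(Y>0).
\end{equation}
For given $y$, the inequality $|s^2-N|\le Z|y|/P_y$ confines $s$ to two intervals of length $O((Z|y|/P_y)^{1/2})$. The number of solutions is therefore
\begin{equation}\label{ysum}
\ll\sum_{y\le P_y}\varrho(ly)\Bigl(1+\frac{Z^{1/2}}{l(yP_y)^{1/2}}\Bigr)\ll(Z/l)^{1/2}\mathscr E(\zv).\qedhere
\end{equation}
\end{proof}

Since $e^{\kappa(h)}$ is $Z^{1/2}$ times the product of the sides of $\zv$, Lemma~\ref{upper} and \eqref{L2} prove the first bound in \eqref{holder}. They do so even without the coprimality conditions.

\section{Counting on ternary quadrics}\label{sec:ternary}

Fix $\xi$ in the interior of $\Cm$. In case (II), assume that $\langle\deg x-\deg y,\xi\rangle\ne0$; by symmetry we take this number to be positive. Let $h=\tau\xi$ with $\tau\to\infty$. All sides are then fixed positive powers of $Z$, and in case (II) we have $P_y\le Z^{1/2-\delta}$. Convergence and boundedness \emph{in probability} refer to $\PP$.

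\subsection{A single quadric}

We need Duke's equidistribution theorem \cite{Du,DSP} in its adelic form; see \cite{CU} and \cite[\S4]{ELMV}. It reads as follows. Let $\mathsf T_i\subset\mathsf G$ be anisotropic maximal tori over $\Q$ whose splitting fields have discriminants tending to infinity in absolute value. Let $g_i\in\mathsf G(\A_\Q)$ be such that the real component of $g_i^{-1}\mathsf T_ig_i$ is fixed. Then the sets $[\mathsf T_i]g_i$, with their probability measures, become equidistributed in $[\mathsf G]$. The hypothesis on the splitting fields rules out an obstruction from spinor norm characters.

Let $D$ be divisible by $c_0$, and let $S$ be the set of its prime factors. Take $f_\infty(\xv)=W_1(\xv/P)$, with $W_1$ smooth and supported in the unit cube. Let $\prod_pf_p$ be the indicator of a residue class modulo $D$. Then $\Rm(1)$ is a weighted count of the integral solutions of $Q(\xv)=N$.

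\begin{prop}\label{single}
As $\tau\to\infty$, we have $Z^{-1/2}\bigl(\Rm(1)-\sigma_\infty\prod_p\sigma_p\bigr)\to0$ in probability.
\end{prop}

\begin{proof}
By Lemma~\ref{char} and \eqref{L2}, we have $|\Delta(\zv)|\to\infty$ in probability. Moreover $\mathscr E(\zv)$, the $M_\psi(\zv)$ for $\psi$ modulo $D$, and the valuations $v_p(N)$ for $p\in S$ are bounded in probability. So is $Z/|N|$, since the real zeros of $F$ form a null set. It therefore suffices to treat a sequence of $\zv$ along which these quantities are bounded and $|\Delta(\zv)|\to\infty$.

\smallskip\noindent\emph{Case {\rm(I)}.}
If the quadric has no rational point, both terms vanish by the Hasse principle. Otherwise let $\xv_0$ be a rational point and $\mathsf T$ its stabilizer. The points of the quadric over $\prod_{p\notin S}\Z_p$ form finitely many orbits $\mathscr O$ under $\mathsf K=\prod_{p\notin S}\mathsf G(\Z_p)$. Write $f=\sum f_{\mathscr O}$ and $\Rm=\sum\Rm_{\mathscr O}$ accordingly.

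For each $\mathscr O$, choose $g_0\in\mathsf G(\A_\Q)$ such that $\yv=g_0^{-1}\xv_0$ lies in $\mathscr O$ outside $S\cup\{\infty\}$. At the places $v\in S\cup\{\infty\}$, Witt's theorem allows us to take $\yv_v$ to be a scalar multiple of one of finitely many fixed vectors. The scalar, divided by $Z^{1/2}$ if $v=\infty$, stays in a compact subset of $\Q_v^\times$.

At these places, multiply $g\mapsto f_v(g\yv_v)$ by a fixed cutoff function whose integral over each coset of the stabilizer of $\yv_v$ is $1$. Let $\Xi$ be the product of the resulting functions and of the indicator of $\mathsf K$. The functions $\Xi$ are uniformly bounded and equicontinuous, and they are supported in a fixed compact set. For a Haar measure on $\mathsf T(\A_\Q)$ that does not depend on the $f_v$ with $v\in S\cup\{\infty\}$, we have
\[
f_{\mathscr O}(g^{-1}\xv_0)=\int_{\mathsf T(\A_\Q)}\Xi(g^{-1}tg_0)\dd t .
\]
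Let $V_{\mathscr O}$ be the volume of $[\mathsf T]$ for this measure, and put $\Theta(g)=\sum_{\gamma\in\mathsf G(\Q)}\Xi(\gamma g)$. Unfolding gives
\[
\Rm_{\mathscr O}(1)=\int_{[\mathsf T]}\Theta(tg_0)\dd t,\qquad
\int_{[\mathsf G]}\Rm_{\mathscr O}=V_{\mathscr O}\int_{[\mathsf G]}\Theta .
\]
By Duke's theorem these quantities differ by $o(V_{\mathscr O})$, uniformly in $\mathscr O$. Now apply the second identity with nonnegative functions at $S\cup\{\infty\}$ that equal $1$ on large balls, so that $\int\Theta\gg1$. Then \eqref{siegel} gives $\sum V_{\mathscr O}\ll Z^{1/2}\mathscr E(\zv)$. Summing over $\mathscr O$ and using \eqref{siegel} again, we obtain the assertion.

\smallskip\noindent\emph{Case {\rm(II)}.}
Put
\[
\varrho_p(y)=|y|_p^{-1}\int_{\Z_p}f_p\Bigl(\frac{s^2-N}{y},y,s\Bigr)\dd s,\qquad
I(y)=|y|^{-1}\int_\R W_1\Bigl(\frac{s^2-N/Z}{y},y,s\Bigr)\dd s .
\]
Then $\sigma_p=\int_{\Z_p}\varrho_p$ and $\sigma_\infty=Z^{1/2}\int_\R I$, and $I(y)\ll|y|^{-1/2}$. By the argument for \eqref{ysum}, the range $|y|<\theta P_y$ contributes $O(\theta^{1/2}Z^{1/2}\mathscr E(\zv))$ to both terms. We discard it for a small fixed $\theta$.

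For the remaining $y$, split $s$ into classes modulo $Dy$. The sum over $s$ is then
\[
\frac{Z^{1/2}}{P_y}\,I(y/P_y)\prod_p\varrho_p(y)+O(\varrho(y)).
\]
By \eqref{rho}, the errors sum to $O(P_y)=o(Z^{1/2})$. By partial summation, it remains to show that the mean of $\prod_p\varrho_p(\pm y)$ over $1\le y\le Y$ is $\prod_p\sigma_p+o(1)$ for $Y\asymp P_y$.

Write $y=y_0y_1$, where $y_0$ is composed of primes in $S$ and $(y_1,D)=1$. Since $\varrho(y_0)\ll y_0^{1/2}$, the bound \eqref{rho} allows us to treat each $y_0$ separately. For fixed $y_0$, the factors at $p\in S$ depend only on $y_1$ modulo $D$, and we expand their product in characters $\psi$ modulo $D$. The other factors have product $\varrho(y_1)$. Comparing Euler factors gives $\varrho=1*\chi_\zv*\beta$ on integers prime to $D$, where $\sum_m|\beta(m)|m^{-3/4}\ll Z^\eps$. The characters $\psi\chi_\zv$ are eventually nonprincipal, so Dirichlet's hyperbola method yields
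\[
\sum_{y_1\le Y}\varrho(y_1)\psi(y_1)=\mathbf 1_{\psi\text{ principal}}\,Y\prod_{p\in S}\Bigl(1-\frac1p\Bigr)\prod_{p\notin S}\sigma_p+O\bigl(M_\psi(\zv)Z^\eps Y^{1-\delta}\bigr).
\]
The error is $o(Y)$, because $Y$ is a positive power of $Z$. The principal character replaces each $\varrho_p$ with $p\in S$ by its integral over $y_0\Z_p^\times$. Summation over $y_0$ completes the proof.
\end{proof}

\subsection{Summation over the quadrics}

We first count without the coprimality conditions outside $S$. Call the resulting normalized count $\nu^S(h)$. We claim that
\begin{equation}\label{limitS}
\nu^S(\tau\xi)\longrightarrow\int W|\omega|_\infty\int\varphi_S\prod_{p\in S}|\omega|_p\cd\prod_{p\notin S}\bigl(1+O(p^{-3/2})\bigr).
\end{equation}
We prove this first with vanishing coordinates of $\xv$ allowed. By Lemma~\ref{upper} and \eqref{L2}, we may approximate $W$ uniformly by sums of smooth products $W_1(\xv)W_0(\zv)$. We may also fix a residue class modulo $D$. The same two bounds give uniform integrability in Proposition~\ref{single}. So we have to average $W_0(\zv/P)Z^{-1/2}\sigma_\infty\prod_p\sigma_p$ over $\zv$ in a residue class.

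Consider the limit in which first $\tau\to\infty$ and then $R\to\infty$. We show that in this limit $\prod_p\sigma_p$ may be replaced by $\prod_{p\le R}\sigma_p$. By \eqref{sigma} and Lemma~\ref{char}(a), the product $\prod_{p>R}\sigma_p(1-\chi_\zv(p)/p)$ tends to $1$ in probability. Next,
\[
L(1,\chi_\zv)=\sum_{m\le R}\frac{\chi_\zv(m)}m+O(M_1(\zv)R^{-\delta}).
\]
For fixed $m$, the mean of $\chi_\zv(m)$ tends to a limit $c_m$. By the Lang--Weil estimate, $c_m\ll l^{-1/3}$, where $l$ is the squarefree integer in the square class of $m$. Thus $\sum_{m,m'}|c_{mm'}|/(mm')$ converges. It follows that $L(1,\chi_\zv)-\prod_{p\le R}(1-\chi_\zv(p)/p)^{-1}$ tends to $0$ in mean square. Finally, for $p\notin S$ the $p$-adic means of $\sigma_p$ and of $\sigma_p^2$ over $\zv$ are both $1+O(p^{-3/2})$. So the truncated products have bounded second moments in the limit, and the replacement is justified.

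For fixed $R$, the remaining local factors are bounded, and they are continuous away from $F=0$. The excluded $\zv$ are negligible by Lemma~\ref{char}(b). Hence the average tends to the product of the local integrals, and Fubini's theorem gives \eqref{limitS}. Since the coordinate hyperplanes are null sets for $|\omega|_\infty$, it follows in turn that solutions with a vanishing coordinate are negligible.

The same estimate for the mean of $\chi_\zv(p)$ gives $\#\Tm(\mathbb F_p)=p^{J-1}(1+O(p^{-3/2}))$. So the product \eqref{peyre} converges absolutely.

\subsection{Proof of Theorem~\ref{thm2}}

We apply \eqref{limitS} with $S$ enlarged to contain all primes up to $R$. By Proposition~\ref{transition}(b), it remains to show that the following solutions are negligible as $\tau\to\infty$ and then $R\to\infty$: those for which some prime $p>R$ divides all variables of a forbidden set $\Sigma$.

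If $\Sigma$ contains two of the $z_j$, then $\zv$ lies in a set of frequency $O(1/R)$. Lemma~\ref{upper} and \eqref{L2} dispose of this case.

Otherwise $\Sigma$ contains a variable of $Q$. In case (I), it then contains all three, by minimality, since they have the same degree. In case (II), it contains $x$ or $y$, since $2\deg s=\deg x+\deg y$. So the second bound in Lemma~\ref{upper} applies. The primes dividing $N\prod_jz_j$ therefore contribute
\[
\ll\EE\Bigl(\mathscr E(\zv)\sum_{p>R,\ p\mid N\prod z_j}p^{-1/2}\Bigr)
\]
to the normalized count. Let $\eta>0$ be small. Only $O(1)$ primes $p>Z^\eta$ occur in the inner sum, and they contribute $O(Z^{-\eta/2})$. For smaller primes, periodicity shows that $p$ occurs with frequency $O(1/p)$, and that distinct $p,p'$ occur together with frequency $O(1/(pp'))$. By Cauchy's inequality and \eqref{L2}, the contribution is $O(R^{-1/2}+Z^{-\eta/2})$.

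If $p\nmid N\prod_jz_j$, the only possibility left is case (II) with $\Sigma=\{x,y\}$. As before, discard $|y|<\theta P_y$, at a cost $O(\theta^{1/2})$. Fix $y$ and a square root $s_0$ of $N$ modulo $y$. On the progression $s=s_0+ky$, where $k\ll_\theta Z^{1/2}/P_y$, we have
\[
x=x_0+2s_0k+yk^2 .
\]
Since $p\mid y$ and $p\nmid2s_0$, the condition $p\mid x$ fixes $k$ modulo $p$. By \eqref{rho}, the number of these solutions for given $\zv$ is
\[
\ll_\theta\sum_{R<p\le P_y}\ \sum_{y\le P_y,\ p\mid y}\varrho(y)\Bigl(\frac{Z^{1/2}}{pP_y}+1\Bigr)
\ll\mathscr E(\zv)\Bigl(\frac{Z^{1/2}}R+P_y\log Z\Bigr).
\]
Average over $\zv$. Then let $\tau\to\infty$, $R\to\infty$ and $\theta\to0$, in this order. \qed

\part{Applications}

\section{Examples}\label{sec:appl}

\subsection{Proof of Corollary~\ref{cor}}

For (a), let $F$ be a term of least weight. All weights, and also the number $2$, are integer multiples of this least weight. So the other terms have total weight at least $2$, and Theorem~\ref{thm1} applies.

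For (b), the form $Q$ pairs the variables of any degree $a$ with those of degree $\deg\Phi-a$. After a graded linear change of variables, it is therefore a linear combination of monomials $xy$ and $s^2$ in disjoint variables. Their total weight is half the rank of $Q$. If $F\ne0$, Theorem~\ref{thm1} applies. If $F=0$, factoriality forces the rank to be at least $5$, and (a) applies.

Part (c) follows from (b) and Theorem~\ref{thm2}. \qed

\subsection{Varieties with a large group of automorphisms}

By \eqref{TN}, Theorem~\ref{thm1} applies to every smooth split projective spherical variety of semisimple rank one and type $T$. In particular it contains \cite[Theorem~10.1]{BBDG1}, with a power saving and without the auxiliary hypotheses. Theorem~\ref{thm2} covers type $N$ in every dimension.

Corollary~\ref{cor}(b) with $F=0$ covers all smooth split projective varieties whose Cox ring is defined by one quadric. The smooth nontoric Fano varieties of Picard rank two with a torus action of complexity one are listed in \cite[Theorem~1.2]{FHN}. Their natural split forms over $\Q$ are covered by our theorems, except for the families numbered 4.C, 5 and 13 there.

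\subsection{Varieties without a dense orbit}

Let $m,a\ge1$. Let $F_0(z_0,\dots,z_m)$ be any nonsingular form of degree $2a$, and let $Q$ be a nondegenerate quadratic form in $l\ge3$ variables. Give the variables $\zv$, $t$, $\xv$ the degrees $(1,0)$, $(-a,1)$, $(0,1)$, respectively. The equation
\[
Q(\xv)=F_0(\zv)t^2
\]
defines a smooth quadric bundle $X\to\mathbb P^m$. Its coordinate ring is geometrically factorial by Nagata's criterion. The torus $\mathbb G_{\rm m}^2$ acts freely away from the loci $\zv=0$ and $(\xv,t)=0$, which have codimension at least $2$. Hence this ring is the Cox ring, and $X$ is split of Picard rank $2$. We have $-K_X=(m+1-a,\,l-1)$, so $X$ is Fano when $a\le m$.

The case $l=3$, $m=a=1$ is the spherical threefold of type II.29 in \cite{BBDG2}. For $a\ge2$, the identity component of the automorphism group acts trivially on the base, because it preserves the hypersurface $F_0=0$. All its orbits then have codimension at least $m$. Our theorems give the Manin--Peyre formula for every choice of $l$, $m$, $a$ and $F_0$ over $\Q$. For $l\ge4$ it holds over every number field, with a power saving.

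\section{Final remarks}\label{sec:final}

Three limitations should be stated. First, Theorem~\ref{thm2} is proved only over $\Q$, and without a power saving. Second, we do not treat quadratic forms of rank $2$. The equation $xy=F(\zv)$ asks for the distribution of the divisors of the values of an arbitrary polynomial, which our methods do not reach. Third, the conjecture is not proved here for all sums of monomials. When the total weight is at most $2$, we cover only equations that contain a ternary quadratic form as a summand.

\end{document}
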